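\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}
\newcommand\GL{\mathrm{GL}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Ind{\mathrm{Ind}}
\newcommand\tr{\operatorname{tr}}
\newcommand\re{\operatorname{Re}}
\newcommand\norm{\mathcal N}
\newcommand\gp{\mathfrak p}
\newcommand\gn{\mathfrak n}

\title{Quantitative Shafarevich Conjecture\\ for Isogeny Classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The abelian varieties of given dimension over a number field~$K$, with good reduction outside a finite set of primes, form at most $N^{c(\log\log N)^2}$ isogeny classes. Here~$N$ is the product of the discriminant of~$K$ and the norms of these primes, and~$c$ depends only on the dimension and on $[K:\Q]$. The same bound holds for $\ell$-adic representations with integral Frobenius polynomials of bounded weight. The recently obtained zero-free half-plane for Dedekind zeta functions lowers the exponent to $c\log\log N$.
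\end{abstract}

\section{Introduction}

The \textsl{Shafarevich conjecture}, proved by Faltings~\cite{Fa83}, says that only finitely many abelian varieties of given dimension over a number field have good reduction outside a given finite set of primes. One half of the proof shows that every isogeny class is finite. The other half is the following statement.

\begin{theorem}[Faltings]
\label{tfal}
Let~$K$ be a number field,~$\Sigma$ a finite set of its prime ideals and~$g$ a positive integer. Then the abelian varieties of dimension~$g$ over~$K$ with good reduction outside~$\Sigma$ form finitely many $K$-isogeny classes.
\end{theorem}

We are interested in the number $I(K,\Sigma,g)$ of these classes. It is natural to measure it against
$$
N=\max\Bigl\{16,\ |D_K|\prod_{\gp\in\Sigma}\norm\gp\Bigr\},
$$
where~$D_K$ is the discriminant and~$\norm$ the absolute norm. One expects a bound polynomial in~$N$. The argument of Faltings (see also~\cite{De84}), combined with the least prime estimate of Lagarias, Montgomery and Odlyzko~\cite{LMO79}, shows that a class is determined by its Frobenius traces at the primes of norm up to~$N^c$. Counting all possible values of these traces gives $\exp(N^c)$. Our main result comes close to the expected bound.

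\begin{theorem}
\label{tmain}
There is a constant~$c$, depending only on~$g$ and $[K:\Q]$, such that
$$
I(K,\Sigma,g)\le N^{c(\log\log N)^2}.
$$
\end{theorem}

In particular, the abelian varieties of dimension~$g$ over~$\Q$ with conductor at most~$X$ form at most $X^{c(\log\log X)^2}$ isogeny classes, for ${X\ge16}$. Quadratic twists already produce a positive power of~$X$, so here the exponent is correct up to the factor $(\log\log X)^2$.

We deduce Theorem~\ref{tmain} from a statement about Galois representations. For a finite set~$S$ of prime numbers, let~$\Q_S$ be the maximal algebraic extension of~$\Q$ unramified outside ${S\cup\{\infty\}}$. Fix a positive integer~$n$, a prime~$\ell$ and a real number ${w\ge1}$. Call a continuous representation ${\rho:\Gal(\Q_S/\Q)\to\GL_n(\Q_\ell)}$ \textsl{admissible} if it is semisimple and, for every ${p\notin S}$, the characteristic polynomial of the Frobenius at~$p$ has integer coefficients of absolute value at most~$p^w$.

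\begin{theorem}
\label{trep}
There is a constant ${c=c(n,\ell,w)}$ with the following property. If ${N\ge16}$ and ${N\ge\prod_{p\in S}p}$, then there are at most $N^{c(\log\log N)^2}$ admissible representations, up to isomorphism.
\end{theorem}

Nothing is assumed about the image of~$\rho$, its reduction modulo~$\ell$, or its behaviour at the primes of~$S$. By the Weil conjectures, the theorem applies to the semisimplified $\ell$-adic homology of all smooth projective varieties over~$\Q$ of bounded dimension and Betti numbers, with good reduction outside~$S$.

The proofs of these two theorems rest on classical results only. In a very recent preprint, building on~\cite{Op26}, Cureton and Thorner~\cite{CT26} obtain the following statement with ${\delta=1/6000}$:
\begin{equation}
\label{eqrh}
\text{no Dedekind zeta function has a zero with $\re s>1-\delta$.}
\end{equation}
We record separately what it gives for our problem.

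\begin{theorem}
\label{tqrh}
Suppose that~(\ref{eqrh}) holds for some ${\delta>0}$. Then the following is true, with constants depending also on~$\delta$.
\begin{enumerate}
\item
The bounds of Theorems~\ref{tmain} and~\ref{trep} can be replaced by $N^{c\log\log N}$.
\item
At most ${(\log N)^{c(|\Sigma|+1)}\le N^{c'}}$ of the classes in Theorem~\ref{tfal} contain a variety whose points of order~$2$ are all $K$-rational. Here~$c$ and~$c'$ depend on~$K$ and~$g$.
\end{enumerate}
\end{theorem}

Polynomial bounds were known for special kinds of abelian varieties. For elliptic curves over~$\Q$ they are due to Brumer and Silverman~\cite{BS96}, and were improved by Helfgott and Venkatesh~\cite{HV06}; these proofs count solutions of explicit Diophantine equations. Von K\"anel~\cite{vK13} treated products of abelian varieties of $\GL_2$-type over~$\Q$, using their modularity; see also~\cite{vKK23}. Neither tool is available for a general abelian variety, and we have found in the literature no bound of comparable strength in that case.

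The proof of Theorem~\ref{trep} runs as follows. Suppose that the Frobenius polynomials of~$\rho$ are known for ${p\le x}$. To know them for ${p\le x^2}$, it suffices to know~$\rho$ modulo~$\ell^k$, with~$k$ proportional to $\log x$. We build this reduction in $O(k)$ steps, each a lifting problem with bounded kernel. Such a problem may have up to~$N^c$ solutions. We show by the large sieve that, if the next step is allowed to depend on the representation, then only $(\log N)^{c\log N/\log x}$ possibilities agree with the known polynomials. The process can stop early, but then the remaining ambiguity is essentially abelian, and class field theory controls it. Thus passing from~$x$ to~$x^2$ costs a factor $N^{c\log\log N}$, and $O(\log\log N)$ such passages lead to ${x=N^c}$.

The use of the large sieve in place of the Riemann hypothesis goes back to Linnik. It was extended to automorphic forms by Duke and Kowalski~\cite{DK00}, and to the Chebotarev theorem in~\cite{PTW20,LTZ24,LS24}. Our Section~\ref{ssieve} follows the method of Lemke Oliver and Smith~\cite{LS24}. The Chebotarev theorem for almost all fields is not sufficient by itself, since one exceptional field may lie inside the fields cut out by very many representations. The new part of our argument, which overcomes this, is in Subsection~\ref{sscos} and Sections~\ref{slift}--\ref{sdouble}.

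We do not reach a polynomial bound for general abelian varieties, even under~(\ref{eqrh}). Nor do we bound the number of varieties inside an isogeny class; for this different problem see Alp\"oge~\cite{Al21}.

Sections~\ref{sfields},~\ref{ssieve} and~\ref{sgroups} are preparatory. Theorem~\ref{trep} is proved in Sections~\ref{sbegin}--\ref{sdouble}, Theorem~\ref{tmain} in Section~\ref{sab}, and Theorem~\ref{tqrh} in Section~\ref{sqrh}.

\subsection{Notation and Conventions}
\label{ssnot}

The letter~$c$ denotes positive constants, not necessarily the same at each occurrence. Unless we say otherwise, they depend only on $n,\ell,w$, and on the parameters~$B$ and~$\varepsilon$ in the statements where these appear.

Adding~$2$ and~$\ell$ to~$S$ and multiplying~$N$ by a constant affects only the value of~$c$ in our theorems. Hence we assume that ${2,\ell\in S}$, that ${N\ge\prod_{p\in S}p}$, and that~$N$ exceeds a suitable constant. Note that ${2^{|S|}\le N}$. We write ${G=\Gal(\Q_S/\Q)}$, and fix a Frobenius element ${\sigma_p\in G}$ for every ${p\notin S}$. All homomorphisms are continuous. For ${x\ge2}$ we put
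\begin{equation}
\label{eomega}
\Omega(x)=(\log Nx)^{1+\log N/\log x}.
\end{equation}

The characteristic polynomial of a matrix~$\gamma$ is~$\chi_\gamma$. The commutator of~$a$ and~$b$ is $[a,b]$, and~$U^e$ is the subgroup generated by the $e$-th powers in a group~$U$. A complex character is \textsl{linear} if it has degree~$1$, and \textsl{monomial} if it is induced from a linear character of a subgroup.

\section{Fields of Bounded Degree}
\label{sfields}

\begin{lemma}
\label{lfields}
Every subfield ${F\subset\Q_S}$ of degree at most~$B$ satisfies ${|D_F|\le N^c}$, and there are at most~$N^c$ such subfields. In particular, there are at most~$N^c$ homomorphisms from~$G$ to a given group of order at most~$B$.
\end{lemma}

\begin{proof}
The standard estimate of the different \cite[\S1]{Se81} gives ${\log|D_F|\le B\log N+|S|B\log B}$. The number of fields of degree~$d$ with ${|D_F|\le X}$ is $O_d(X^{(d+2)/4})$ by Schmidt~\cite{Sc95}.
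\end{proof}

Let~$\Gamma$ be a finite group and~$A$ a normal subgroup. If two homomorphisms ${\varphi,\varphi_0:G\to\Gamma}$ agree modulo~$A$, then the map ${z(g)=\varphi(g)\varphi_0(g)^{-1}}$ takes values in~$A$ and satisfies
\begin{equation}
\label{ecoc}
z(gh)=z(g)\cdot\varphi_0(g)z(h)\varphi_0(g)^{-1}.
\end{equation}
Let ${\psi_0(g)\in\Aut(A)}$ be conjugation by $\varphi_0(g)$. Then~(\ref{ecoc}) means that
\begin{equation}
\label{epsi}
\psi=(z,\psi_0):G\to A\rtimes\Aut(A)
\end{equation}
is a homomorphism. Given~$\varphi_0$, it determines~$\varphi$. Lemma~\ref{lfields} therefore implies the following.

\begin{lemma}
\label{llift}
If ${|A|\le B}$, then a homomorphism ${G\to\Gamma/A}$ has at most~$N^c$ lifts to~$\Gamma$, where~$c$ does not depend on~$\Gamma$. \qed
\end{lemma}

Lifting modulo $\ell,\ell^2,\ldots,\ell^k$ in turn, we obtain a first estimate.

\begin{corollary}
\label{ctriv}
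There are at most~$N^{ck}$ homomorphisms ${G\to\GL_n(\Z/\ell^k)}$. \qed
\end{corollary}

For abelian groups the dependence on~$k$ is much better.

\begin{lemma}
\label{lab}
Let~$H$ be an open subgroup of~$G$ of index at most~$B$. Then there are at most $N^c\ell^{ck}$ homomorphisms ${H\to\Z/\ell^k}$.
\end{lemma}

\begin{proof}
Let~$F$ be the fixed field of~$H$. By class field theory, the abelianization of~$H$ is an extension of the narrow class group of~$F$ by a quotient of the product of the local unit groups at the primes~$\gp$ above~$S$. The narrow class number is at most~$N^c$, by Minkowski's bound and Lemma~\ref{lfields}. If ${\gp\nmid\ell}$, the local unit group has at most $\norm\gp$ homomorphisms to $\Z/\ell^k$, and the product of these norms is at most~$N^B$. There are at most~$B$ primes above~$\ell$, and each of their unit groups is topologically generated by ${B+1}$ elements.
\end{proof}

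The last lemma of this section is the argument of Faltings and Serre.

\begin{lemma}
\label{lfs}
Let~$\rho$ and~$\rho'$ be non-isomorphic admissible representations.
\begin{enumerate}
\item
\label{ifs}
There exist a quotient~$E$ of~$G$ of order at most $\ell^{2n^2}$ and a conjugacy class ${D\subset E}$ such that ${\tr\rho(g)\ne\tr\rho'(g)}$ whenever~$g$ maps into~$D$.
\item
We have ${\tr\rho(\sigma_p)\ne\tr\rho'(\sigma_p)}$ for some ${p\le N^c}$ outside~$S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since~$G$ is compact, we may assume that both representations take values in $\GL_n(\Z_\ell)$. The $\Z_\ell$-span~$R$ of the pairs $(\rho(g),\rho'(g))$ is an algebra of rank at most~$2n^2$. The difference~$\tau$ of the two traces is a non-zero linear form on~$R$, because the representations are semisimple. Write ${\tau(R)=\ell^v\Z_\ell}$. The image~$E$ of~$G$ in $(R/\ell R)^\times$ spans $R/\ell R$, so ${\ell^{-v}\tau\bmod\ell}$ is a non-zero class function on~$E$. This proves the first part.

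By~\cite{LMO79}, every conjugacy class in the Galois group of a Galois number field~$F$ contains the Frobenius of an unramified prime ${p\le2|D_F|^{c_0}}$, where~$c_0$ is absolute. Take for~$F$ the compositum of the field cut out by~$E$ and the field generated by the square root of $\prod_{p\in S}p$. It lies in~$\Q_S$, has bounded degree, and is ramified at every prime of~$S$. The second part follows from Lemma~\ref{lfields}.
\end{proof}

\section{A Large Sieve for Monomial Characters}
\label{ssieve}

Let ${F\subset\Q_S}$ be a field of degree at most~$B$, and put ${H=\Gal(\Q_S/F)}$. For a character~$\theta$ of~$H$ and a prime~$\gp$ of~$F$ not above~$S$, we write $\theta(\gp)$ for the value of~$\theta$ at the Frobenius.

\begin{proposition}
\label{psieve}
Let ${\theta_1,\ldots,\theta_M}$ be pairwise orthogonal characters of~$H$, each of them a monomial character of a quotient of order at most~$B$. Let ${0<\varepsilon\le1}$ and ${x\ge8B^4}$. Let~$P$ be a set of at least ${\varepsilon x/\log x}$ primes of~$F$, not above~$S$, with norms in $(x/2,x]$. Assume that there are complex numbers~$b_\gp$, independent of~$i$, with ${|b_\gp|\le1}$ and
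$$
\Bigl|\sum_{\gp\in P}b_\gp\theta_i(\gp)\Bigr|\ge\varepsilon|P|\qquad(i=1,\ldots,M).
$$
Then ${M\le\Omega(x)^c}$.
\end{proposition}

\begin{proof}
Call a prime of~$F$ \textsl{allowed} if it is not above~$S$ and its norm exceeds~$4B^4$. Below,~$\gn$ runs over the integral ideals composed of allowed primes, and $\theta_i(\gn)$ is defined by complete multiplicativity. For ${Y\ge3}$ put
$$
T_{ij}=\sum_\gn\theta_i(\gn)\overline{\theta_j(\gn)}\exp(-\norm\gn/Y).
$$
We have ${|\theta_i(\gp)|\le B}$. Hence, with ${t=1+1/\log Y}$,
\begin{equation}
\label{ediag}
T_{ii}\le cY\prod_{\gp\text{ allowed}}\bigl(1-B^2\norm\gp^{-t}\bigr)^{-1}\le cY\zeta(t)^c\le cY(\log Y)^c.
\end{equation}

Now let ${i\ne j}$. By Mackey's formula, $\theta_i\bar\theta_j$ is a sum of at most~$B^2$ characters induced from linear characters~$\lambda$ of subgroups of a quotient of~$H$ of order at most~$B^2$. No~$\lambda$ is trivial, since~$\theta_i$ and~$\theta_j$ are orthogonal. Therefore the Artin $L$-function $L(s,\theta_i\bar\theta_j)$ is a product of entire Hecke $L$-functions. The discriminants and the norms of the conductors involved are at most~$N^c$, by Lemma~\ref{lfields} and the conductor-discriminant formula. The convexity bound \cite[Chapter~5]{IK04} gives
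$$
|L(s,\theta_i\bar\theta_j)|\le N^c(2+|s|)^c\qquad(3/4\le\re s\le2).
$$
Write
$$
\sum_\gn\theta_i(\gn)\overline{\theta_j(\gn)}\norm\gn^{-s}=L(s,\theta_i\bar\theta_j)R(s).
$$
For ${\re s\ge3/4}$, the Euler factor of $R(s)$ at an allowed prime is holomorphic and equal to ${1+O(\norm\gp^{-3/2})}$. At each of the other ${O(|S|)}$ primes it is a polynomial in $\norm\gp^{-s}$ of absolute value at most~$2^{B^2}$. Thus $R(s)$ is holomorphic and bounded by~$N^c$ in this half-plane. Expressing~$T_{ij}$ by Mellin inversion and moving the contour to ${\re s=3/4}$, we obtain
\begin{equation}
\label{eoff}
|T_{ij}|\le N^cY^{3/4}\qquad(i\ne j).
\end{equation}

The characters~$\theta_i$ are distinct, so ${M\le N^c}$ by Lemma~\ref{lfields}. By~(\ref{ediag}) and~(\ref{eoff}), there is a constant ${c_1\ge1}$ such that for ${Y\ge N^{c_1}}$ the largest eigenvalue of the Gram matrix $(T_{ij})$ is at most $cY(\log Y)^c$. For such~$Y$ and arbitrary complex~$a_\gn$ it follows that
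\begin{equation}
\label{els}
\sum_{i=1}^M\Bigl|\sum_{\norm\gn\le Y}a_\gn\theta_i(\gn)\Bigr|^2\le cY(\log Y)^c\sum_{\norm\gn\le Y}|a_\gn|^2.
\end{equation}

Take ${m=\lceil c_1\log N/\log x\rceil}$ and ${Y=x^m}$. Let~$a_\gn$ be the sum of ${b_{\gp_1}\cdots b_{\gp_m}}$ over the $m$-tuples of primes from~$P$ with product~$\gn$. Then ${|a_\gn|\le m!}$ and ${\sum|a_\gn|\le|P|^m}$. The inner sum on the left of~(\ref{els}) is the $m$-th power of $\sum b_\gp\theta_i(\gp)$. Hence
$$
M(\varepsilon|P|)^{2m}\le cx^m(\log Y)^c\,m!\,|P|^m.
$$
Since ${m!\le m^m}$ and ${m\log x=\log Y}$, we get ${M\le c(\log Y)^c(\varepsilon^{-3}\log Y)^m}$. It remains to note that ${\log Y\le c_1\log Nx}$.
\end{proof}

\section{Lemmas on Groups}
\label{sgroups}

\subsection{Induced Characters}

Let~$A$ be a normal subgroup of a finite group~$E$. Denote by $\Theta(E,A)$ the set of characters $\Ind_H^E\lambda$, where~$H$ is a subgroup of~$E$ and~$\lambda$ is a linear character of~$H$, non-trivial on ${H\cap A}$. By Frobenius reciprocity, no irreducible constituent of such a character is trivial on~$A$.

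The next lemma is a special case of a theorem of Lemke Oliver and Smith \cite[Section~2]{LS24}; see also~\cite{LTZ24}. This case has a short proof.

\begin{lemma}
\label{lspan}
Assume that~$A$ is solvable. Then every class function on~$E$ with sum zero on each coset of~$A$ is a linear combination of elements of $\Theta(E,A)$.
\end{lemma}

\begin{proof}
It suffices to show that a class function~$f$ orthogonal to $\Theta(E,A)$ is constant on the cosets of~$A$. We use induction on~$|A|$, the case ${A=1}$ being trivial. Let~$W$ be the last non-trivial term of the derived series of~$A$. It is abelian and normal in~$E$.

Fix ${h\in E}$ and put ${H=\langle h\rangle W}$. Conjugating by ${v\in W}$, we see that the function ${y\mapsto f(hy)}$ on~$W$ is invariant under translation by $h^{-1}vhv^{-1}$. Hence its Fourier expansion involves only characters~$\lambda$ of~$W$ fixed by~$h$. Such a~$\lambda$ extends to a linear character of~$H$, because $H/W$ is cyclic. If ${\lambda\ne1}$, then $f|_H$ is orthogonal to all these extensions. They differ by the characters of $H/W$, so a suitable linear combination of them is supported on~$hW$, and we obtain ${\sum_{y\in W}f(hy)\bar\lambda(y)=0}$. Thus~$f$ is constant on~$hW$. Now apply the induction hypothesis to ${A/W\subset E/W}$.
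\end{proof}

\subsection{Subgroups of $\GL_n(\Z/\ell^k)$}

\begin{lemma}
\label{lrank}
There is a number ${r=r(n,\ell)}$ such that every subgroup~$\Gamma$ of $\GL_n(\Z/\ell^k)$ is generated by~$r$ elements. In particular, there are at most~$\ell^{ck}$ such subgroups. Moreover, ${[\Gamma:\Gamma^e]}$ is bounded in terms of $n$, $\ell$ and~$e$.
\end{lemma}

\begin{proof}
The first statement holds because $\GL_n(\Z_\ell)$ has finite rank \cite[Chapter~5]{DDMS}. Further, $\Gamma/\Gamma^e$ has an $\ell$-subgroup~$H$ of index at most~$\ell^{n^2}$. A maximal abelian normal subgroup~$W$ of~$H$ has order at most~$e^r$. It is its own centralizer in~$H$, so ${|H|\le|W|\cdot|\Aut(W)|}$.
\end{proof}

\subsection{Characteristic Polynomials on Cosets}
\label{sscos}

Let~$\Gamma$ be a group of ${n\times n}$ matrices over a commutative ring. We call a normal subgroup~$U$ of~$\Gamma$ \textsl{terminal} if the function ${\gamma\mapsto\chi_\gamma}$ is constant on at least one coset of~$U$ in~$\Gamma$. We show first that if~$U$ is not terminal, then this is already visible in a bounded quotient of~$U$.

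\begin{lemma}
\label{ltop}
Let~$\Gamma$ be a subgroup of $\GL_n(\Z/\ell^k)$, and~$U$ a normal subgroup of~$\Gamma$ which is not terminal. Then~$\Gamma$ has a normal subgroup ${U'\subsetneq U}$, with ${[U:U']\le\ell^{4^n}}$, such that the following holds. For every polynomial~$f$, the image of the set ${\{\gamma\in\Gamma:\chi_\gamma=f\}}$ in $\Gamma/U'$ contains no whole coset of $U/U'$.
\end{lemma}

\begin{proof}
Let~$\tilde\gamma$ be the direct sum of the exterior powers $\bigwedge^j\gamma$ for ${j=1,\ldots,n}$. This is a matrix of size less than~$2^n$. Up to sign, the non-leading coefficients of~$\chi_\gamma$ are the numbers $\tau_j(\tilde\gamma)$, where~$\tau_j$ is the trace of the $j$-th block.

Let~$I$ be the $\Z/\ell^k$-module spanned by the matrices ${\tilde u-1}$ with ${u\in U}$. It is stable under conjugation by~$\tilde\gamma$ for ${\gamma\in\Gamma}$, and under multiplication by~$\tilde u$ for ${u\in U}$. Hence
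$$
U'=\{u\in U:\tilde u-1\in\ell I\}
$$
is a normal subgroup of~$\Gamma$. Two elements ${u_1,u_2\in U}$ lie in the same coset of~$U'$ if and only if ${\tilde u_1-\tilde u_2\in\ell I}$. Therefore ${[U:U']\le|I/\ell I|\le\ell^{4^n}}$. If ${U'=U}$, then ${I=\ell I}$, so ${I=0}$ and ${U=1}$; but the trivial subgroup is terminal. Thus ${U'\ne U}$.

Suppose that the image in question contains a coset $\gamma U/U'$. We may assume that ${\chi_\gamma=f}$. Consider the linear forms ${L_j(X)=\tau_j(\tilde\gamma X)}$. For every ${u\in U}$ there is ${u_1\in uU'}$ with ${\chi_{\gamma u_1}=\chi_\gamma}$, that is, with ${L_j(\tilde u_1-1)=0}$ for all~$j$. It follows that ${L_j(\tilde u-1)\in\ell L_j(I)}$. Hence ${L_j(I)=\ell L_j(I)}$, and so ${L_j(I)=0}$ for all~$j$. This means that the characteristic polynomial is constant on~$\gamma U$, a contradiction.
\end{proof}

Next we show that a terminal subgroup is almost central, as far as characteristic polynomials can tell. We begin over the complex numbers.

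\begin{lemma}
\label{lexact}
There is a positive integer ${e=e(n)}$ with the following property. If~$\Gamma$ is a subgroup of $\GL_n(\C)$ and~$U$ is a terminal normal subgroup of~$\Gamma$, then
$$
\chi_{\eta[u^e,\gamma^e]}=\chi_\eta\qquad(u\in U,\quad\gamma,\eta\in\Gamma).
$$
\end{lemma}

\begin{proof}
Replacing~$\C^n$ by the sum of its composition factors does not change characteristic polynomials. So we may assume that~$\Gamma$ acts semisimply. By Clifford's theorem,~$U$ acts semisimply as well. Let~$\mathbf U$ be the Zariski closure of~$U$. Its identity component~$\mathbf U^\circ$ is reductive, and the characteristic polynomial is constant on $\gamma_0\mathbf U$ for some ${\gamma_0\in\Gamma}$.

We claim that~$\mathbf U^\circ$ is a torus. If not, fix a Borel subgroup of~$\mathbf U^\circ$ and a maximal torus in it. All such pairs are conjugate, so some ${\gamma_1\in\gamma_0\mathbf U^\circ}$ normalizes both. This element permutes the positive coroots. It therefore commutes with their sum~$\kappa$, which is a non-trivial one-parameter subgroup of~$\mathbf U^\circ$. The eigenvalues of $\gamma_1\kappa(t)$ are then of the form $\alpha_it^{m_i}$, where ${\alpha_i\ne0}$ and not all~$m_i$ vanish. So the characteristic polynomial varies with~$t$, a contradiction.

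The elements of~$\mathbf U$ preserving every weight space of~$\mathbf U^\circ$ form a closed subgroup of index at most~$n!$, which centralizes~$\mathbf U^\circ$. Like every complex algebraic group, it has a finite subgroup~$F$ meeting all its components \cite[Lemme~5.11]{BS64}. By Jordan's theorem,~$F$ has an abelian subgroup~$F_1$ of index bounded in terms of~$n$. Thus $\mathbf U^\circ F_1$ is a diagonalizable subgroup of~$\mathbf U$ whose index is at most some number ${J=J(n)\ge n}$.

Put ${e=J!}$. Then~$U^e$ lies in $\mathbf U^\circ F_1$, so it is diagonalizable. It is also normal in~$\Gamma$. Hence~$\Gamma$ permutes its weight spaces, and~$\gamma^e$ preserves each of them. It follows that ${[u^e,\gamma^e]=1}$.
\end{proof}

From now on~$e$ is the number from this lemma. The Nullstellensatz transfers the lemma to finite rings, with a linear loss of precision.

\begin{lemma}
\label{lapprox}
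There is a positive integer ${C=C(n,\ell)}$ with the following property. Let ${k=Cm}$ with ${m\ge1}$, let~$\Gamma$ be a subgroup of $\GL_n(\Z/\ell^k)$, and let~$U$ be a terminal normal subgroup of~$\Gamma$. Then
$$
\chi_{\eta[u^e,\gamma^e]}\equiv\chi_\eta\pmod{\ell^m}\qquad(u\in U,\quad\gamma,\eta\in\Gamma).
$$
\end{lemma}

\begin{proof}
Let ${X_0,X_1,X_2,X_3}$ be generic ${n\times n}$ matrices, and let~$\mathcal O$ be the ring generated over~$\Z$ by their entries and the inverses of their determinants. Let~$\mathcal U$ be the normal closure of~$X_1$ in the group generated by the four matrices. Let ${\mathfrak a\subset\mathcal O}$ be the ideal generated by the coefficients of the polynomials ${\chi_{X_0V}-\chi_{X_0}}$ for ${V\in\mathcal U}$.

By Lemma~\ref{lexact}, every coefficient~$f$ of ${\chi_{X_3[X_1^e,X_2^e]}-\chi_{X_3}}$ vanishes at all complex zeros of~$\mathfrak a$. Hence there are positive integers~$a$ and~$b$, depending only on~$n$, such that ${bf^a\in\mathfrak a}$ for each of these~$f$.

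Choose~$\gamma_0$ so that the characteristic polynomial is constant on $\gamma_0U$, and specialize $(X_0,X_1,X_2,X_3)$ to $(\gamma_0,u,\gamma,\eta)$. The ideal~$\mathfrak a$ maps to zero, so ${bf^a=0}$ in $\Z/\ell^k$. If ${C=a+\operatorname{ord}_\ell b}$, this forces ${f\equiv0\pmod{\ell^m}}$.
\end{proof}

\section{Beginning the Proof of Theorem~\ref{trep}}
\label{sbegin}

For ${x\ge2}$, let $\nu(x)$ be the number of distinct sequences
$$
\bigl(\chi_{\rho(\sigma_p)}\bigr)_{p\le x,\ p\notin S}
$$
as~$\rho$ runs over the admissible representations. By Lemma~\ref{lfs}, there is a constant~$c_2$ such that the number of admissible representations equals $\nu(x)$ for all ${x\ge N^{c_2}}$.

Every admissible representation may be assumed to take values in $\GL_n(\Z_\ell)$. If ${\ell^m>2x^w}$, then its reduction modulo~$\ell^m$ determines the sequence above. Corollary~\ref{ctriv} therefore gives
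\begin{equation}
\label{estart}
\nu(x)\le N^{c\log x}.
\end{equation}
With ${x=N^{c_2}}$ this yields the bound $N^{c\log N}$. We shall use~(\ref{estart}) only for ${x=(\log N)^2}$, and continue with the following proposition.

\begin{proposition}
\label{pdouble}
For ${(\log N)^2\le x\le N^{c_2}}$ we have
$$
\nu(x^2)\le N^{c\log\log N}\nu(x).
$$
\end{proposition}

Until the end of its proof we fix such an~$x$, and denote by~$P$ the set of primes in $(x/2,x]$ outside~$S$. Since ${|S|\le2\sqrt x}$ and~$N$ is large, we have ${|P|\ge x/(3\log x)}$.

\section{Lifts with Conditions at Small Primes}
\label{slift}

Here we improve on Lemma~\ref{llift} for lifts which satisfy a non-trivial condition at every prime of~$P$. We cannot show that these lifts are few. We show instead that they fall into few families, and that inside each family they agree somewhat further than before.

\begin{proposition}
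\label{plift}
Let~$\Gamma$ be a finite group and ${A\ne1}$ a solvable normal subgroup of order at most~$B$. For every ${p\in P}$ let ${C_p\subset\Gamma}$ be a union of conjugacy classes which contains no whole coset of~$A$. Let~$\Phi$ be a set of surjective homomorphisms ${\varphi:G\to\Gamma}$ which agree modulo~$A$ and satisfy
$$
\varphi(\sigma_p)\in C_p\qquad(p\in P).
$$
Then~$\Phi$ is a union of at most $\Omega(x)^c$ subsets with the following property: for each of them there is a normal subgroup ${Z\subsetneq A}$ of~$\Gamma$ modulo which all its members agree.
\end{proposition}

\begin{proof}
Fix ${\varphi_0\in\Phi}$. For ${\varphi\in\Phi}$ define~$z_\varphi$ and ${\psi_\varphi=(z_\varphi,\psi_0)}$ as in~(\ref{epsi}), and put ${G_0=\ker\psi_0}$. The restriction of~$z_\varphi$ to~$G_0$ is a homomorphism. Computing in the semidirect product, we find
\begin{equation}
\label{econj}
z_\varphi(ghg^{-1})=\varphi(g)z_\varphi(h)\varphi(g)^{-1}\qquad(g\in G,\quad h\in G_0).
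\end{equation}

Let ${J\subset G_0}$ be an open normal subgroup of~$G$ of index at most ${B\cdot B!}$. Say that~$J$ \textsl{captures}~$\varphi$ if ${Z=z_\varphi(J)}$ is a proper subgroup of~$A$. By~(\ref{econj}) and the surjectivity of~$\varphi$, the group~$Z$ is normal in~$\Gamma$. Since ${z_\varphi(hg)=z_\varphi(h)z_\varphi(g)}$ for ${h\in J}$, the map ${z_\varphi\bmod Z}$ is a function on $G/J$. There are at most~$c$ possibilities for~$Z$ and this function, and they determine~$\varphi$ modulo~$Z$. Thus the homomorphisms captured by a given~$J$ form at most~$c$ subsets of the required kind.

Now choose ${\varphi_1,\varphi_2,\ldots\in\Phi}$ one after another, as long as possible, so that~$\varphi_j$ is captured by none of the groups
$$
G_0,\ J_1,\ \ldots,\ J_{j-1},\qquad\text{where}\quad\psi_i=\psi_{\varphi_i},\quad J_i=\ker\psi_i.
$$
Since~$J_i$ captures~$\varphi_i$ and~$\Phi$ is finite, the process stops after some number~$M$ of steps. Every element of~$\Phi$ is then captured by one of ${G_0,J_1,\ldots,J_M}$. It remains to prove that ${M\le\Omega(x)^c}$.

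There are ${q\in\Aut(A)}$ and ${P'\subset P}$ with ${|P'|\ge|P|/B!}$ such that ${\psi_0(\sigma_p)=q}$ for all ${p\in P'}$. Put
$$
H=\psi_0^{-1}(\langle q\rangle),\qquad E=A\rtimes\langle q\rangle,\qquad\Theta=\Theta(E,A),
$$
and let~$F$ be the fixed field of~$H$. For ${p\in P'}$ we have ${\sigma_p\in H}$, so~$\sigma_p$ is a Frobenius element of a prime of~$F$ of norm~$p$.

As~$G_0$ does not capture~$\varphi_i$, we have ${\psi_i(H)=E}$. Hence, for ${\theta\in\Theta}$, the function ${\theta\circ\psi_i}$ is a monomial character of a bounded quotient of~$H$. For fixed~$\theta$ these characters are pairwise orthogonal. Indeed, let ${i<j}$. A common irreducible constituent of ${\theta\circ\psi_i}$ and ${\theta\circ\psi_j}$ is trivial on~$J_i$, and it has the form ${\pi\circ\psi_j}$ with~$\pi$ a constituent of~$\theta$. But ${\psi_j(J_i)=A}$, so~$\pi$ would be trivial on~$A$, which is impossible.

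For ${p\in P'}$ put
$$
D_p=\{(a,q)\in E:a\varphi_0(\sigma_p)\in C_p\}.
$$
This is a proper subset of the coset~$Aq$, and it contains $\psi_i(\sigma_p)$ for every~$i$. It is stable under conjugation by~$A$, because~$C_p$ is. Since ${E=A\langle y\rangle}$ for every ${y\in Aq}$, it is stable under conjugation by~$E$. Therefore
$$
f_p=\mathbf 1_{D_p}-\frac{|D_p|}{|A|}\mathbf 1_{Aq}
$$
is a class function on~$E$ with sum zero on each coset of~$A$, and ${f_p(\psi_i(\sigma_p))\ge1/B}$ for every~$i$.

By Lemma~\ref{lspan} we can write ${f_p=\sum_{\theta\in\Theta}b_{p,\theta}\,\theta}$. Up to isomorphism there are only finitely many possibilities for $(A,q,D_p)$, so we can do this with ${|b_{p,\theta}|\le c}$. Summing over~$P'$, we find for each~$i$ a character ${\theta\in\Theta}$ such that
$$
\Bigl|\sum_{p\in P'}b_{p,\theta}\,\theta(\psi_i(\sigma_p))\Bigr|\ge\frac{|P'|}{B|\Theta|}.
$$
The numbers $b_{p,\theta}$ do not depend on~$i$. Rescale them and apply Proposition~\ref{psieve}, with parameters depending only on~$B$. It shows that each~$\theta$ serves at most $\Omega(x)^c$ indices~$i$. Since ${|\Theta|\le c}$, the proof is complete.
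\end{proof}

\section{Cells}
\label{scells}

Let~$m$ be the least integer with ${\ell^m>2x^{2w}}$, and put ${k=Cm}$, with~$C$ as in Lemma~\ref{lapprox}. Thus ${k\le c\log x}$.

Fix a subgroup~$\Gamma$ of $\GL_n(\Z/\ell^k)$, and fix a polynomial~$Q_p$ over $\Z/\ell^k$ for every ${p\in P}$. Let~$\Psi$ be the set of surjective homomorphisms ${\varphi:G\to\Gamma}$ such that
$$
\chi_{\varphi(\sigma_p)}=Q_p\qquad(p\in P).
$$
Let~$U_0$ consist of the elements of~$\Gamma$ congruent to~$1$ modulo~$\ell$. It is an $\ell$-group of order at most $\ell^{n^2k}$, and its exponent divides~$\ell^k$.

Let ${U\subset U_0}$ be a normal subgroup of~$\Gamma$. By a \textsl{cell of level~$U$} we mean a subset of~$\Psi$ whose members agree modulo~$U$. The cell is \textsl{terminal} if~$U$ is terminal.

\begin{proposition}
\label{pcells}
The set~$\Psi$ is a union of at most $N^c\Omega(x)^{ck}$ terminal cells.
\end{proposition}

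\begin{proof}
By Lemma~\ref{lfields}, the set~$\Psi$ is a union of at most~$N^c$ cells of level~$U_0$.

Consider a cell whose level~$U$ is not terminal, and take~$U'$ from Lemma~\ref{ltop}. Apply Proposition~\ref{plift} to the reductions modulo~$U'$ of the members of the cell. Here the ambient group is $\Gamma/U'$, the subgroup~$A$ is $U/U'$, we have ${B=\ell^{4^n}}$, and~$C_p$ is the image of ${\{\gamma:\chi_\gamma=Q_p\}}$. We find that the cell is a union of at most $\Omega(x)^c$ cells whose levels are proper subgroups of~$U$.

Repeat this until all cells are terminal. A strictly decreasing chain of subgroups of~$U_0$ has at most $n^2k$ steps, whence the result.
\end{proof}

\section{Terminal Cells}
\label{sterm}

To every ${\varphi\in\Psi}$ we attach the function ${g\mapsto\chi_{\varphi(g)}\bmod\ell^m}$ on~$G$, and call it the \textsl{type} of~$\varphi$. A terminal cell may be large, but it contains few types.

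\begin{proposition}
\label{pterm}
The members of a terminal cell have at most $N^c\ell^{ck}$ types.
\end{proposition}

\begin{proof}
Let~$U$ be the level of the cell. The set
$$
\Delta=\bigl\{\gamma\in\Gamma:\chi_{\eta\gamma}\equiv\chi_\eta\pmod{\ell^m}\text{ for all }\eta\in\Gamma\bigr\}
$$
is a normal subgroup of~$\Gamma$, and the type of~$\varphi$ depends only on ${\varphi\bmod\Delta}$. By Lemma~\ref{lapprox}, the image~$A$ of~$U^e$ in $\Gamma/\Delta$ commutes with the image of~$\Gamma^e$. In particular,~$A$ is abelian. By Lemma~\ref{lrank} it embeds in $(\Z/\ell^k)^r$.

The index ${[U:U^e]}$ is bounded, again by Lemma~\ref{lrank}. By Lemma~\ref{llift}, the cell splits into at most~$N^c$ parts, in each of which all homomorphisms agree modulo~$U^e$. Fix one part and an element~$\varphi_0$ of it. For~$\varphi$ in this part, the map
$$
z:G\to A,\qquad z(g)=\varphi(g)\varphi_0(g)^{-1}\bmod\Delta,
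$$
determines the type of~$\varphi$.

The subgroup ${H=\varphi_0^{-1}(\Gamma^e)}$ has bounded index in~$G$. By~(\ref{ecoc}) we have ${z(hg)=z(h)z(g)}$ for ${h\in H}$ and ${g\in G}$. Thus~$z$ is determined by its restriction to~$H$, which is a homomorphism, and by its values at a set of coset representatives. Lemma~\ref{lab} leaves at most $N^c\ell^{ck}$ choices for the restriction. For the values there are at most ${|A|^{[G:H]}\le\ell^{ck}}$ choices.
\end{proof}

\section{From~$x$ to~$x^2$}
\label{sdouble}

We can now prove Proposition~\ref{pdouble}. Consider the admissible representations with given Frobenius polynomials at all ${p\le x}$ outside~$S$. For ${p\in P}$, let~$Q_p$ be the reduction of the given polynomial modulo~$\ell^k$.

The reduction modulo~$\ell^k$ of such a representation belongs to the set~$\Psi$ attached to its image~$\Gamma$. By Lemma~\ref{lrank} there are at most~$\ell^{ck}$ possible images. Since ${\ell^m>2x^{2w}}$, the type of the reduction determines the Frobenius polynomials at all ${p\le x^2}$ outside~$S$. Propositions~\ref{pcells} and~\ref{pterm} now give
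$$
\nu(x^2)\le N^c\ell^{ck}\Omega(x)^{ck}\,\nu(x).
$$
Recall that ${k\le c\log x}$ and ${x\le N^{c_2}}$. Hence ${\ell^{ck}\le N^c}$, and by~(\ref{eomega})
$$
k\log\Omega(x)\le c(\log x+\log N)\log\log Nx\le c\log N\log\log N.
$$
This proves Proposition~\ref{pdouble}.

To finish, start from ${x=(\log N)^2}$, where~(\ref{estart}) gives ${\nu(x)\le N^{c\log\log N}}$. After at most $c\log\log N$ squarings we pass~$N^{c_2}$. Each of them multiplies the bound by $N^{c\log\log N}$. Theorem~\ref{trep} follows. \qed

\section{Abelian Varieties}
\label{sab}

We turn to Theorem~\ref{tmain}. Put ${d=[K:\Q]}$. Let~$S$ consist of~$2$, the primes dividing~$D_K$ and the primes below~$\Sigma$. Their product is at most~$2N$.

Let~$X$ be one of the varieties to be counted. Its Weil restriction~$Y$ from~$K$ to~$\Q$ is an abelian variety of dimension~$gd$. The rational Tate module $V_2(Y)$ is induced from $V_2(X)$. Hence it is unramified outside~$S$, and~$Y$ has good reduction there. By Faltings~\cite{Fa83}, this module is semisimple and determines~$Y$ up to isogeny.

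Put ${n=2gd}$. By Weil, the Frobenius polynomial of~$Y$ at ${p\notin S}$ has integer coefficients of absolute value at most ${2^np^{n/2}\le p^{2n}}$. So $V_2(Y)$ is admissible with ${\ell=2}$ and ${w=2n}$, and Theorem~\ref{trep} bounds the number of isogeny classes of~$Y$.

Finally,~$X$ is a quotient of the base change of~$Y$ to~$K$, which is isogenous to a product of at most~$gd$ simple varieties. Hence at most~$2^{gd}$ isogeny classes of~$X$ correspond to one class of~$Y$. This proves Theorem~\ref{tmain}. \qed

\section{On the Zero-Free Half-Plane}
\label{sqrh}

Assume~(\ref{eqrh}), with ${\delta\le1/2}$, and let the constants depend on~$\delta$. There are now no exceptional fields, and the sieve is not needed. An effective Chebotarev theorem under~(\ref{eqrh}) is given by Frei, Sofos and Widmer~\cite{FSW26}. We need only the following weak form, whose proof is standard.

\begin{lemma}
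\label{lcheb}
Let ${F\subset\Q_S}$ be a Galois number field of degree at most~$B$. Then every ${\sigma\in\Gal(F/\Q)}$ is a Frobenius element of a prime ${p\le(\log N)^c}$ outside~$S$.
\end{lemma}

\begin{proof}
Let~$F'$ be the fixed field of~$\sigma$. The function~$\zeta_F$ is the product of the Hecke $L$-functions $L(s,\lambda)$ of~$F'$ attached to the characters~$\lambda$ of $\langle\sigma\rangle$. So none of them vanishes for ${\re s>1-\delta}$. On the line ${\re s=1-\delta/2}$ their logarithmic derivatives are $O(\log(N(2+|s|)))$, by \cite[Proposition~5.7]{IK04} and Lemma~\ref{lfields}.

Apply Mellin inversion to these logarithmic derivatives, move the contour to this line, multiply by $\bar\lambda(\sigma)$ and average over~$\lambda$. We obtain
$$
\sum\log\norm\gp\cdot\exp(-\norm\gp^j/x)=\frac{x}{|\langle\sigma\rangle|}+O\bigl(x^{1-\delta/2}\log N\bigr),
$$
where the sum is over the prime powers~$\gp^j$ of~$F'$, not above~$S$, with Artin symbol~$\sigma$. (The primes above~$S$ contribute $O(\log N\log x)$, which is absorbed in the error.) The terms where $\norm\gp^j$ is not a prime number contribute $O(x^{1/2})$. Those with ${\norm\gp^j>x^2}$ contribute $O(1)$. For ${x=(\log N)^{3/\delta}}$ and~$N$ large, some other term must be present, and it gives the required prime.
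\end{proof}

Together with part~\ref{ifs} of Lemma~\ref{lfs}, this shows that an admissible representation is determined by its Frobenius polynomials at the primes up to $(\log N)^c$. Hence it is determined by its reduction modulo~$\ell^m$, for some ${m\le c\log\log N}$. Corollary~\ref{ctriv} and the argument of Section~\ref{sab} give the first part of Theorem~\ref{tqrh}.

For the second part we keep the notation of Section~\ref{sab}, and let the constants depend on~$K$. Let~$L$ be the Galois closure of~$K$. If $X[2]$ is rational over~$K$, then $Y[2]$ is rational over~$L$. The representation $V_2(Y)$ then factors through $\Gal(L'/\Q)$, where~$L'$ is the maximal pro-$2$ extension of~$L$ inside~$\Q_S$.

The proof of Lemma~\ref{lab} shows that $\Gal(L'/L)$ has at most $2^{c(|\Sigma|+1)}$ homomorphisms to $\Z/2$, because the class group is now fixed and each prime of odd norm contributes a factor~$2$. By the Burnside basis theorem, this pro-$2$ group is topologically generated by ${c(|\Sigma|+1)}$ elements. The same then holds for $\Gal(L'/\Q)$, with a larger~$c$. The number of homomorphisms from this group to $\GL_n(\Z/2^m)$ is therefore at most
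$$
2^{cm(|\Sigma|+1)}\le(\log N)^{c(|\Sigma|+1)}.
$$
Since ${|\Sigma|\le c\log N/\log\log N}$, the last quantity is at most a fixed power of~$N$. Theorem~\ref{tqrh} is proved. \qed

\end{document}
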